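\documentclass[11pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cS{{\mathcal S}}
\newcommand\cB{{\mathcal B}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\fa{{\mathfrak a}}
\newcommand\bC{{\mathbf C}}
\newcommand\cusp{{\rm cusp}}
\newcommand\cont{{\rm cont}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title[Horocycle Flows on Surfaces with Cusps]{Limit Theorems for Horocycle Flows\\ on Surfaces with Cusps}
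\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the growth exponents of ergodic integrals, and prove limit theorems, for the horocycle flow on every non-compact hyperbolic surface of finite area. The continuous spectrum makes the variance grow linearly, but only through rare initial points. For a typical point its place is taken by the scattering resonances.

On the modular surface, the scaling exponents in the strip $0<\re s<1/2$ are exactly the numbers $\rho/2$, where $\rho$ is a non-trivial zero of the Riemann zeta function. These zeros and the Maass cusp forms give a complete set of obstructions to solving the cohomological equation in $L^p$ for $0<p<1$.

The proofs compare an arbitrary orbit with the closed orbits, by means of Poincar\'e series which have simple poles along closed horocycles.
\end{abstract}

\maketitle
\tableofcontents

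\section{Introduction}

\subsection{Outline of the main results.}

Let $\{h_t\}$ be the horocycle flow of a non-compact hyperbolic surface of finite area. We study the ergodic integrals
$$
S_Tf=\int_0^T f\circ h_t\,dt
$$
of a smooth, rapidly decreasing function $f$ of zero average, as random variables on the unit tangent bundle.

For compact surfaces this problem was treated by Bufetov and Forni \cite{BF}. There $S_Tf$ is essentially a sum of terms $T^s$, with $s(1-s)$ an eigenvalue of the Laplacian, multiplied by bounded random variables. In particular the $L^2$ norm gives the typical size. A surface with cusps has the continuous spectrum $[1/4,\infty)$, so one might expect a continuum of terms with $\re s=1/2$.

This expectation is correct for the variance and wrong for the distribution. We attach to $f$ a discrete set of exponents, which come from cusp forms and from scattering resonances. If $\theta(f)$ is the supremum of their real parts, then the $L^p$ norm of $S_Tf$, for $0<p\le2$, grows with the exponent
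$$
\max\{\theta(f),\,1-1/p\}
$$
(Theorem~\ref{thm:moments}). The term $1-1/p$ is produced by points which stay near a closed orbit, and it is absent only if $f$ integrates to zero over every closed orbit. When $\theta(f)<1/2$, the same number $\theta(f)$ governs the smoothed integrals along every orbit (Theorem~\ref{thm:orbits}).

There are accordingly two kinds of limit theorems. At the scale $T^{1/2}$ only the cusp forms survive, and the limit laws have compact support (Theorem~\ref{thm:limit1}). At the scale of a resonance the limit laws have only finitely many moments (Theorem~\ref{thm:limit2}).

The results are most complete for the modular surface, whose resonances are the halves of the non-trivial zeros of $\zeta$. Every zero is the scaling exponent of a limit theorem, and there are no other such exponents below $1/2$ (Theorem~\ref{thm:hurst}). A function is the coboundary of a transfer function with some finite moment if and only if it is annihilated by the invariant distributions of the Maass cusp forms and of the zeros (Theorem~\ref{thm:modular}). Neither theorem assumes anything about the position or the multiplicity of the zeros.

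The idea of the proof is the following. The integrals of $f$ over closed horocycles of length at most $R$ can be removed by an explicit coboundary, whose transfer function has simple poles along those horocycles. What remains is small in a Hilbert space sense, because the closed horocycles determine all invariant distributions outside the cuspidal spectrum. We choose $R$ according to the orbit segment under study.

\subsection{Historical remarks.}

Non-closed horocycles on a surface of finite area are equidistributed by a theorem of Dani and Smillie \cite{DS}. Long closed horocycles were studied through Eisenstein series by Zagier \cite{Za} and Sarnak \cite{Sa}. Zagier observed that on the modular surface the rate $L^{-3/4+\varepsilon}$, for the closed horocycle of length $L$, is equivalent to the Riemann hypothesis. This is close in spirit to the theorem of Franel on Farey fractions \cite{Fr}.

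Flaminio and Forni \cite{FF} classified the invariant distributions and solved the cohomological equation in Sobolev spaces. They and Str\"ombergsson \cite{St} bounded the averages along arbitrary orbits. Apart from logarithms and small eigenvalues, the rate in \cite{St} is $r^{-1/2}$, in the parameter $r$ of Theorem~\ref{thm:orbits} below. The limit theorems of \cite{BF} were given a short proof by Ravotti \cite{Rav}, based on a differential equation which goes back to Ratner \cite{Rat} and Burger \cite{Bu}. Our Lemma~\ref{lem:ode} is a Hilbert space version of that argument. Both \cite{BF} and \cite{Rav} concern compact surfaces.

That ergodic integrals of a parabolic flow are governed by resonances of the renormalizing dynamics is the principle of Giulietti and Liverani \cite{GL}; see \cite{AB} for horocycle flows on closed manifolds. In the presence of cusps, resonances were introduced for the wave equation in \cite{LP} and for the geodesic flow in \cite{GW}. Spaces on which the zeros of $\zeta$ appear as a spectrum were constructed by Zagier \cite{Za}, Connes \cite{Co} and Meyer \cite{Me}, and the Poisson summation in Lemma~\ref{lem:poisson} is the classical mechanism behind them. Theorem~\ref{thm:modular} gives such a space a dynamical meaning. Our transfer functions are small divisor series like those in Kesten's work on rotations \cite{Ke}.

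\subsection{Definitions and notation.}
\label{sec:def}

Let $\Gamma$ be a non-uniform lattice in $G=PSL(2,\R)$, and let $SM=\Gamma\backslash G$ carry its invariant probability measure. Put
$$
n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
h_t(x)=xn(t),\quad g_\tau(x)=xa(e^\tau).
$$
Let $U$, $X$, $V$ generate the flows $\{h_t\}$, $\{g_\tau\}$ and the opposite horocycle flow, so that $[X,U]=U$, $[X,V]=-V$ and $[U,V]=2X$. We write $Z=1-X$. The Casimir operator is $\Omega=X^2-X+UV$. The norms $\|\cdot\|_{W^m}$ and $\|\cdot\|_{C^m}$ measure all derivatives of order at most $m$ along $U,X,V$, in $L^2$ and in $L^\infty$ respectively. The \emph{renormalized ergodic integral}
$$
J_f(\tau)=(S_{e^\tau}f)\circ g_{-\tau}
$$
has the same law as $S_{e^\tau}f$. From $J_f(\tau)(y)=e^\tau\int_0^1f(yn(u)a(e^{-\tau}))\,du$ we see that $J_f'=J_{Zf}$.

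For each of the $\kappa$ cusps $\fa$, fix $\sigma_\fa\in G$ which conjugates its stabilizer to $n(\Z)$. For $x=\Gamma g$ consider the sets of row vectors, taken up to sign,
$$
\Lambda_\fa(x)=(0,1)\,\sigma_\fa^{-1}\Gamma g,\qquad \Lambda(x)=\bigcup_\fa\Lambda_\fa(x).
$$
Vectors are written $v=(c,d)$, so that $vn(t)=(c,d+ct)$. The \emph{height} of $x$ is $Y(x)=\max\{1,\max_{v\in\Lambda(x)}|v|^{-2}\}$. Let $\cS$ be the space of smooth complex functions on $SM$ of zero average whose derivatives of all orders are $O(Y^{-N})$ for every $N$. It contains the compactly supported smooth functions of zero average.

Each cusp has one closed orbit of every length $L>0$. For $f\in\cS$ let
$$
P_f(L)=\Big(\int_0^Lf\big(\Gamma\sigma_\fa a(1/L)n(t)\big)\,dt\Big)_\fa\in\C^\kappa,
\qquad Q_f(L)=L^{1/2}\int_0^LP_f(\ell)\,\ell^{-3/2}\,d\ell .
$$
Thus $P_f=LQ_f'-Q_f/2$. Our Mellin transform is $\hat P(s)=\int_0^\infty P(L)L^{-s}\,dL/L$, and
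$$
\hat Q_f(s)=\hat P_f(s)/(s-1/2)\qquad(\re s>1).
$$
The function $\hat P_f$ is meromorphic in $\re s>0$, and its poles are \emph{resonances}, that is, poles of the scattering matrix (see \cite{Sa} and \S\ref{sec:eis}). The finitely many resonances in $(1/2,1)$ are denoted by $\nu_j$.

A distribution $D$ is \emph{invariant} if $D\circ U=0$. It has \emph{exponent} $s$ if $D\circ(Z-s)^k=0$ for some $k$. Consider an irreducible unitary representation of the principal or complementary series, so that $\Omega=s(s-1)$ with $0<\re s<1$. By \cite[Theorem 3.2]{FF} its invariant distributions form a space of dimension two, with exponents $s$ and $1-s$. When the representation is a cuspidal component of $L^2(SM)$ we call them \emph{Maass distributions}.

\begin{definition}
For $f\in\cS$, the set $\Exp(f)$ consists of the exponents of the Maass distributions which do not vanish on $f$, and of the poles of $\hat Q_f$ in $\re s>0$. We put
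$$
\theta(f)=\sup\big(\{0\}\cup\{\re s: s\in\Exp(f)\}\big).
$$
The same supremum, over the Maass exponents only, is denoted by $\theta_\cusp(f)$.
\end{definition}

\subsection{Growth of ergodic integrals.}

For $p>0$ let
$$
\gamma_p(f)=\inf\{\alpha>0:\ \|S_Tf\|_p=O(T^\alpha)\text{ as }T\to\infty\}.
$$

\begin{theorem}\label{thm:moments}
Let $f\in\cS$ and $0<p\le2$. Then
$$
\gamma_p(f)=\begin{cases}\max\{\theta(f),\,1-1/p\}&\text{if }P_f\not\equiv0,\\ \theta(f)&\text{if }P_f\equiv0.\end{cases}
$$
\end{theorem}

\begin{theorem}\label{thm:orbits}
Let $f\in\cS$, $\chi\in C_c^\infty(\R)$ and $\theta(f)<\alpha<1/2$. There is $C>0$ such that, for every $x\in SM$ and $T\ge1$,
$$
\Big|\frac1T\int_\R\chi(t/T)f(h_tx)\,dt\Big|\le C\,r^{\alpha-1},\qquad r=\frac{T}{Y(g_{\log T}x)}.
$$
\end{theorem}

The closed orbits show that the bound fails for $0<\alpha<\theta(f)$.

\subsection{Limit theorems.}

\begin{theorem}\label{thm:limit1}
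Let $f\in\cS$ and $\theta=\theta(f)$.
\begin{enumerate}
\item If $\theta>1/2$, then $e^{-\theta\tau}J_f(\tau)$ converges in $L^2$ to a non-zero limit.
\item Suppose that $\theta\le1/2$ and $1/2\notin\Exp(f)$. There is an $L^2$-convergent series $\cB(\tau)=\sum_se^{i\tau\im s}\beta_s$, with one non-zero term for each Maass exponent $s$ of $f$ on the line $\re s=1/2$, such that $\sup_\tau\|\cB(\tau)\|_\infty<\infty$ and
$$
\lim_{\tau\to\infty}\|e^{-\tau/2}J_f(\tau)-\cB(\tau)\|_p=0\qquad\text{for all }p<2.
$$
For $p=2$ the limit exists, and it is positive unless $P_f\equiv0$.
\end{enumerate}
\end{theorem}

In the second case, a definite part of the variance is lost in the limit whenever $P_f\not\equiv0$. If $f$ is also orthogonal to the cusp forms, then $S_Tf/\|S_Tf\|_2$ tends to zero in probability. The next theorem treats the smaller scales. It turns an expansion for the closed orbits into a limit theorem for the typical ones.

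\begin{theorem}\label{thm:limit2}
Let $f\in\cS$ and $\theta_\cusp(f)<\theta<1/2$, with $1-\theta\notin\{\nu_j\}$. Suppose that for some $\delta>0$
$$
Q_f(L)=\sum_nA_nL^{s_n}+O(L^{\theta-\delta})\qquad(L\to\infty).
$$
Here the sum is non-empty, the numbers $s_n=\theta+it_n$ are distinct, $A_n\ne0$, and $\sum|A_n||s_n|^k<\infty$ for all $k$. Then there are functions $\beta_n$ such that, for $1\le p<1/(1-\theta)$, the series $\cB(\tau)=\sum_ne^{it_n\tau}\beta_n$ converges absolutely in $L^p$ and
$$
\lim_{\tau\to\infty}\|e^{-\theta\tau}J_f(\tau)-\cB(\tau)\|_p=0 .
$$
For every $\tau$, the moment of $\cB(\tau)$ of order $1/(1-\theta)$ is infinite.
\end{theorem}

\subsection{The cohomological equation.}

A function $f$ is an \emph{$L^p$-coboundary} if there is $u\in L^p(SM)$ such that, for each $T$, $S_Tf=u\circ h_T-u$ almost everywhere. Let $f^\cusp$ be the projection of $f$ on the cuspidal subspace.

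\begin{theorem}\label{thm:cohomology}
Let $f\in\cS$.
\begin{enumerate}
\item If $f$ is an $L^p$-coboundary for some $p>0$, then $\Exp(f)$ is empty.
\item If $f^\cusp$ is an $L^2$-coboundary and $Q_f(L)=O(L^{-\delta})$ for some $\delta>0$, then $f$ is an $L^p$-coboundary for every $p<1$.
\item If $f$ is an $L^1$-coboundary, then $P_f\equiv0$.
\end{enumerate}
\end{theorem}

Thus for $p\ge1$ each closed orbit is an obstruction, while for $p<1$ only the asymptotics of $Q_f$ matter.

\subsection{The modular surface.}

Let now $\Gamma=PSL(2,\Z)$. We shall see that for $f\in\cS$ the function $\cZ_f(s)=\zeta(2s)\hat P_f(s)$ is entire. To a non-trivial zero $\rho$ of $\zeta$, of multiplicity $m_\rho$, we attach the invariant distributions
$$
D_{\rho,k}(f)=\cZ_f^{(k)}(\rho/2),\qquad 0\le k<m_\rho ,
$$
of exponent $\rho/2$.

\begin{theorem}\label{thm:modular}
The distributions $D_{\rho,k}$ are linearly independent. For $f\in\cS$ the following are equivalent:
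\begin{enumerate}
\item $f$ is an $L^p$-coboundary for some $p>0$;
\item $f$ is an $L^p$-coboundary for every $p<1$;
\item all Maass distributions and all $D_{\rho,k}$ vanish on $f$;
\item all Maass distributions vanish on $f$, and $P_f(L)\to0$ as $L\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:hurst}
Let $0<\re s<1/2$. There exists $f\in\cS$ such that $e^{-s\tau}J_f(\tau)$ converges in $L^1$ to a non-zero limit if and only if $\zeta(2s)=0$.
\end{theorem}

\begin{corollary}\label{cor:RH}
Let $\Theta=\sup\re\rho$. The maximum of $\gamma_1(f)$, over the functions $f\in\cS$ orthogonal to the cusp forms, equals $\Theta/2$. In particular, the Riemann hypothesis holds if and only if $\|S_Tf\|_1=O(T^{1/4+\varepsilon})$ for all such $f$ and all $\varepsilon>0$.
\end{corollary}

The recent preprint \cite{OAI}, which we do not use, asserts that $\Theta\le7/8$. Granting it, the maximum above is at most $7/16$.

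\begin{corollary}\label{cor:trichotomy}
Assume that the non-trivial zeros are simple, lie on the critical line, and satisfy $1/\zeta'(\rho)=O(|\rho|^C)$ for some $C$. Then every $f\in\cS$ falls into exactly one of three cases: Theorem~\ref{thm:limit1}(2) applies with $\cB\not\equiv0$; Theorem~\ref{thm:limit2} applies with $\theta=1/4$; or $f$ is a measurable coboundary. The last case is equivalent to the conditions of Theorem~\ref{thm:modular}.
\end{corollary}

\begin{remark}
Three questions are left open. Transfer functions with no finite moment are treated only under the hypothesis of Corollary~\ref{cor:trichotomy}. For a general lattice, Theorem~\ref{thm:cohomology} does not decide the effect of resonances on or near the line $\re s=0$. Finally, we do not decide whether the law of $\cB(\tau)$ really depends on $\tau$, which is the question raised in \cite{BF} for compact surfaces.
\end{remark}

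\subsection{Organization of the paper.}

In Section~\ref{sec:spectral} we bound the non-cuspidal part of an ergodic integral in $L^2$ in terms of the closed orbits. In Section~\ref{sec:deviation} we construct the singular Poincar\'e series and prove Theorems~\ref{thm:moments}, \ref{thm:orbits} and~\ref{thm:cohomology}. The limit theorems are proved in Section~\ref{sec:limit}, and the results on the modular surface in Section~\ref{sec:modular}. The proofs of Lemmas~\ref{lem:ode} and~\ref{lem:growth} are postponed to Section~\ref{sec:technical}.

\section{Closed Horocycles and the Spectral Decomposition.}
\label{sec:spectral}

\subsection{Constant terms.}

The determinant of two distinct vectors of $\Lambda(x)$ is a non-zero lower left entry of some $\sigma_\fa^{-1}\gamma\sigma_{\mathfrak b}$, $\gamma\in\Gamma$, and so is bounded away from zero. The vectors of length at most $\varrho$ therefore have directions $\gg\varrho^{-2}$ apart. Hence, uniformly in $x$,
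\begin{equation}\label{eq:count}
\#\{v\in\Lambda(x):|v|\le\varrho\}\ll1+\varrho^2 .
\end{equation}
The \emph{constant term} of a function $w$ on $SM$ is the even function on $\R^2\setminus\{0\}$ given by $w_\fa((0,1)g)=\int_0^1w(\Gamma\sigma_\fa n(u)g)\,du$. For even $\phi$ we have the unfolding formula
\begin{equation}\label{eq:unfold}
\int_{SM}w(x)\sum_{v\in\Lambda_\fa(x)}\phi(v)\,dx=c_\Gamma\int_{\R^2}w_\fa(v)\phi(v)\,dv .
\end{equation}
It gives, together with \eqref{eq:count} and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\vol\{Y>R\}\ll R^{-1},\qquad \int_{|v|\le\varrho}|w_\fa|^p\,dv\ll_\varrho\|w\|_p^p\quad(p\ge1).
\end{equation}
For $f\in\cS$, the constant term $f_\fa$ extends to a smooth function on $\R^2$ which vanishes to infinite order at the origin. Since $U,X,V$ act on the plane by linear vector fields which span the tangent space away from the origin,
\begin{equation}\label{eq:symbol}
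|\partial^kf_\fa(v)|\ll_k(1+|v|)^{-|k|}.\qquad\text{Moreover}\quad P_f(L)=\big(Lf_\fa(0,\sqrt L)\big)_\fa .
\end{equation}
We have $P_{Zf}=L\partial_LP_f$ and $Q_{Zf}=L\partial_LQ_f$. Write
$$
[Q]_k(L)=\max_{0\le i\le k}|(L\partial_L)^iQ(L)| .
$$
Each $[Q_f]_k$ is rapidly decreasing as $L\to0$ and is $O(L)$ as $L\to\infty$. By the Landau--Kolmogorov inequality, if a function $Q$ with $[Q]_k=O(L)$ for all $k$ is $O(L^\alpha)$, then $[Q]_k=O(L^{\alpha+\varepsilon})$ for all $k$ and $\varepsilon>0$. We refer to this as \emph{interpolation}.

A unit ball in $G$ covers its image around $y\in SM$ at most $O(Y(y))$ times. The Sobolev inequality therefore reads
\begin{equation}\label{eq:sobolev}
|w(y)|\ll Y(y)^{1/2}\|w\|_{W^2}.
\end{equation}
If $w$ is cuspidal and $Y(y)$ is large, then $w$ has zero mean on a closed curve of constant height and of length $\ll Y(y)^{-1}$ through $y$. Applying \eqref{eq:sobolev} to the gradient, we get $\|w\|_\infty\ll\|w\|_{W^3}$ for cuspidal $w$.

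\subsection{Irreducible representations.}

Let $\pi_s$ be the representation of $G$ on the smooth even functions on $\R^2\setminus\{0\}$ which are homogeneous of degree $-2s$. For $\re s=1/2$, and for $0<s<1$, it is the space of smooth vectors of the irreducible unitary representation with $\Omega=s(s-1)$. The definitions of $S_Tw$ and $J_w$ make sense in any unitary representation.

\begin{lemma}\label{lem:ode}
Let $w$ be a smooth vector in a non-trivial irreducible unitary representation, and let $\tau\ge0$.
\begin{enumerate}
\item Let $\Omega=s(s-1)$ with $0<\re s<1$ and $s\ne1/2$. Then
$$
J_w(\tau)=e^{s\tau}B_s(w)+e^{(1-s)\tau}B_{1-s}(w)+O(\|w\|_{W^1}),
$$
where both coefficients have norm $\ll(1+|s|)|2s-1|^{-1}\|w\|_{W^1}$. The constants depend only on $\re s$. For $s=1/2$ the main term is replaced by $e^{\tau/2}(B(w)+\tau B'(w))$. Uniformly for $\re s=1/2$, we have $\|J_w(\tau)\|\ll(1+\tau)e^{\tau/2}\|w\|_{W^1}$.
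\item The coefficient $B_s(w)$ vanishes (for $s=1/2$: both coefficients vanish) if and only if all invariant distributions of exponent $s$ vanish on $w$. In the model $\pi_{1-s}$ with $s\neq1/2$,
$$
B_s(\xi)=\xi(0,1)B_s(\xi_0),\qquad\text{where }\xi_0(v)=|v|^{2s-2}\text{ and }B_s(\xi_0)\ne0 .
$$
\item In the discrete series of weight $2k$, $\|J_w(\tau)\|\ll\|w\|_{W^1}$ uniformly for $k\ge2$, and $\|J_w(\tau)\|\ll(1+\tau)\|w\|_{W^1}$ for $k=1$.
\end{enumerate}
\end{lemma}

The proof is in \S\ref{sec:ode}. Only finitely many cuspidal components lie in the complementary series. Summing over all cuspidal components, we obtain for $T\ge1$ and all $k\ge0$
\begin{equation}\label{eq:cuspbound}
\|S_TZ^kf^\cusp\|_2\ll_{f,k}T^{\theta_\cusp(f)}\log2T .
\end{equation}

\subsection{Smoothed integrals.}

For $\chi\in C_c^\infty(\R)$ and $y=g_{\log T}x$ put
$$
I_\chi w(y,T)=\int\chi(t/T)w(h_tx)\,dt=T\int\chi(u)\,w\big(yn(u)a(1/T)\big)\,du .
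$$
An integration by parts gives, for $p\ge1$,
\begin{equation}\label{eq:smoothbysharp}
\|I_\chi w(\cdot,T)\|_p\ll_\chi\sup_{0\le t\le T}\|S_tw\|_p .
\end{equation}
In the other direction, there are $\chi_0,\chi_1\in C_c^\infty(0,\infty)$ such that the indicator function of $(0,1)$ equals $\chi_0(u)+\sum_{i\ge1}(\chi_1(2^iu)+\chi_1(2^i(1-u)))$. With $\chi_2(u)=\chi_1(-u)$ we get, for $1\le p\le\infty$,
\begin{equation}\label{eq:whitney}
\|S_Tw\|_p\le\sum_{i\ge0}\sum_{l=0}^2\|I_{\chi_l}w(\cdot,2^{-i}T)\|_p .
\end{equation}
If the integer translates of $\chi$ sum to $1$, then
\begin{equation}\label{eq:closed}
I_\chi w(\Gamma\sigma_\fa,L)=Lw_\fa(0,\sqrt L).
\end{equation}

\begin{lemma}\label{lem:smooth}
For $T\ge1$ we have $\|I_\chi w(\cdot,T)\|_{C^m}\ll T\|w\|_{C^m}$ and
$$
\|I_\chi w(\cdot,T)\|_{W^m}\ll\max_{k\le m}\sup_{t\le T}\|S_tZ^kw\|_2+\|w\|_{W^m}.
$$
\end{lemma}

\begin{proof}
For $W$ in the Lie algebra write ${\rm Ad}(n(-u))W=p_1U+p_2X+p_3V$, with polynomials $p_i(u)$. The map ${\rm Ad}(a(T))$ multiplies $U,X,V$ by $T,1,T^{-1}$, and $TU$ acts on the integrand as $\partial_u$. Hence
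$$
WI_\chi w=-I_{(p_1\chi)'}w+I_{p_2\chi}Xw+T^{-1}I_{p_3\chi}Vw .
$$
Iterate this identity. Bound the terms with a factor $T^{-1}$ trivially, and the others trivially or by \eqref{eq:smoothbysharp}.
\end{proof}

\subsection{Eisenstein series.}
\label{sec:eis}

For $f\in\cS$ and $\re s>1$ let
$$
F_s(v)=\Big(\int_0^\infty f_\fa(\sqrt Lv)L^{1-s}\frac{dL}L\Big)_\fa .
$$
Then $F_s\in\pi_{1-s}^\kappa$ and $F_s(0,1)=\hat P_f(s)$. By \eqref{eq:unfold}, the equivariant map $f\mapsto F_s$ is adjoint to the formation of Eisenstein series. Let $\bC(s)$ be the scattering matrix. For $0<\re s<1$, let $\cN_s:\pi_s\to\pi_{1-s}$ be the equivariant isomorphism which multiplies the function $e^{2in\omega}$ on the unit circle by $\prod_{0\le l<|n|}(1-s+l)/(s+l)$. We use the following standard facts; see \cite{Se}, \cite{Iw}, \cite{Bo}, and \cite{La} for vectors which are smooth but not finite under rotations.

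\smallskip
(E1) The functions $F_s$ and $\bC(s)$ are meromorphic in $\re s>0$. In $\re s\ge1/2$ they have at most simple poles, at $1$ and at the $\nu_j$. For $0<\re s<1$,
$$
F_s=\bC(s)\cN_sF_{1-s},\qquad \bC(s)\bC(1-s)=I,
$$
and $\bC(s)\cN_s$ is unitary for $\re s=1/2$.

(E2) There is an orthogonal equivariant decomposition $f=f^\cusp+\sum_jf^{(j)}+f^\cont$. The map $f^\cont\mapsto(F_{1/2+it})_{t>0}$ is a constant multiple of a unitary equivalence of the continuous part of $L^2(SM)$ with $\int^\oplus_{t>0}\pi^\kappa_{1/2-it}\,dt$. The residual component $f^{(j)}$ lies in a finite sum of copies of $\pi_{1-\nu_j}$, on which $f^{(j)}\mapsto\Res_{\nu_j}F_s$ is injective. Its constant terms are homogeneous of degree $2\nu_j-2$.

(E3) For every $a$, the matrix $\bC(s)$ is bounded in $1/2\le\re s\le a$, $|\im s|\ge1$. Its determinant is $(\Gamma(s-1/2)/\Gamma(s))^\kappa$ times a non-zero Dirichlet series which converges absolutely for $\re s>1$. The number of resonances with $|s|\le R$ is $O(R^2)$.

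\smallskip
By Lemma~\ref{lem:ode}(2), the coefficient of $e^{\nu_j\tau}$ for $f^{(j)}$ vanishes exactly when $\hat P_f$ is regular at $\nu_j$. Hence, for $T\ge1$,
\begin{equation}\label{eq:L2bound}
\|S_Tf^\cont\|_2\ll\|f\|_{W^1}T^{1/2}\log2T,\qquad\|S_Tf\|_2\ll_fT^{\max\{\theta(f),1/2\}}\log2T .
\end{equation}
For $w\in\cS$ put $\lambda_j(w)=\Res_{s=\nu_j}\bC(s)\hat P_w(1-s)$. By (E1) the function $\bC(s)\hat P_w(1-s)$ is the value at $(0,1)$ of $\cN_s^{-1}F_s$, where $F_s$ is the transform of $w$. Its pole at $\nu_j$ is therefore at most simple, and $\lambda_j(Zw)=(1-\nu_j)\lambda_j(w)$.

\begin{lemma}\label{lem:L2}
Let $w\in\cS$ satisfy $Q_w=O(L^\alpha)$ for some $\alpha<1/2$. For all $T>0$,
$$
\|S_T(w-w^\cusp)\|_2\ll T^{1/2}\Big(\int_0^\infty[Q_w]_2^2\,\frac{dL}{L^2}\Big)^{1/2}+\sum_jT^{1-\nu_j}|\lambda_j(w)|+\|w\|_{W^1},
$$
with a constant depending only on $\Gamma$.
\end{lemma}

\begin{proof}
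We may assume $T\ge1$. Apply Lemma~\ref{lem:ode} to $F_s$ for $s=1/2+it$. Since $\|\xi_0\|_{W^1}\ll1+|s|$,
\begin{equation}\label{eq:Bs}
\|B_s(F_s)\|=|\hat P_w(s)|\,\|B_s(\xi_0)\|\ll(1+|s|)^2|\hat Q_w(s)| .
\end{equation}
By (E1), $\|B_{1-s}(F_s)\|=\|B_{1-s}(F_{1-s})\|$, which is bounded by \eqref{eq:Bs} at the point $1-s$. By (E2) and the Plancherel formula for the Mellin transform, these coefficients contribute the first term of the estimate. The remainders contribute $O(\|w\|_{W^1})$.

For $w^{(j)}$ the coefficient of $T^{\nu_j}$ vanishes, because $\hat P_w$ is holomorphic in $\re s>\alpha$. We compute the coefficient of $T^{1-\nu_j}$ in the model $\pi_{\nu_j}^\kappa$. There $w^{(j)}$ corresponds to $\cN_{\nu_j}^{-1}\Res_{\nu_j}F_s$, whose value at $(0,1)$ is $\lambda_j(w)$. Lemma~\ref{lem:ode}(2) completes the proof.
\end{proof}

The next lemma, proved in \S\ref{sec:growth}, says that the poles of $\hat Q_f$ determine the growth of $Q_f$. It requires no information on the spacing of the resonances.

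\begin{lemma}\label{lem:growth}
If $f\in\cS$ and $\hat Q_f$ has no pole in $\re s>\alpha$, where $\alpha\ge0$, then $[Q_f]_k=O(L^{\alpha+\varepsilon})$ for all $k$ and all $\varepsilon>0$.
\end{lemma}

\section{Singular Poincar\'e Series and Deviation of Ergodic Integrals.}
\label{sec:deviation}

\subsection{Coboundaries with prescribed integrals over closed orbits.}

Let $q=(q_\fa):(0,\infty)\to\C^\kappa$ be smooth and zero for large $L$, with every $[q]_k$ rapidly decreasing as $L\to0$. Put
$$
\Phi_\fa(v)=-\frac14\int_{|v|^2}^\infty q_\fa(\ell)\frac{d\ell}\ell,\qquad\text{so that}\quad\partial_d\Phi_\fa(v)=\frac{d\,q_\fa(|v|^2)}{2|v|^2},
$$
and define
$$
f_q(x)=\sum_\fa\sum_{v\in\Lambda_\fa(x)}\partial_d^2\Phi_\fa(v),\qquad u_q(x)=\sum_\fa\sum_{v\in\Lambda_\fa(x)}\frac1c\,\partial_d\Phi_\fa(v).
$$
The function $u_q$ is defined off the closed orbits, which consist of the points $x$ for which $\Lambda(x)$ meets the line $c=0$.

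\begin{lemma}\label{lem:poincare}
The function $f_q$ belongs to $\cS$ and satisfies
$$
f_q^\cusp=0,\qquad S_Tf_q=u_q\circ h_T-u_q,\qquad Q_{f_q}=q .
$$
Its derivatives of order at most $m$ at $x$ are $\ll\sum_{v\in\Lambda(x)}|v|^{-2}[q]_{m+1}(|v|^2)$.
\end{lemma}

\begin{proof}
The bound on the derivatives follows by differentiating term by term. When $Y(x)$ is large only the shortest vector contributes, so $f_q$ is rapidly decreasing. By \eqref{eq:unfold} it has zero average and is orthogonal to the cusp forms. The coboundary equation holds because $U$ acts on the plane as $c\,\partial_d$.

Let $x=\Gamma\sigma_\fa a(1/L)$. Each set $\Lambda_{\mathfrak b}(x)$ is invariant under $n(L\Z)$. The orbit of a vector with $c\ne0$ contributes $\int_\R\partial_d^2\Phi_{\mathfrak b}(c,d+ct)\,dt=0$ to the integral over the closed horocycle. The only other vector is $(0,\sqrt L)\in\Lambda_\fa(x)$, and it contributes
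$$
L\,\partial_d^2\Phi_\fa(0,\sqrt L)=Lq_\fa'(L)-q_\fa(L)/2 .
$$
Hence $Q_{f_q}=q$.
\end{proof}

For example, let $q\ne0$ have compact support. Then $f_q$ has compact support, and the laws of $S_Tf_q$ form a tight family, although by Theorem~\ref{thm:limit1} their variance grows linearly.

\subsection{The main estimate (proof of Theorem~\ref{thm:orbits}).}

Fix a smooth function $\eta$ on $[0,\infty)$ which equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$.

\begin{lemma}\label{lem:main}
Let $f\in\cS$ and $\theta_\cusp(f)<\alpha<1/2$, with $1-\alpha\notin\{\nu_j\}$. Suppose that
$$
A=\limsup_{L\to\infty}L^{-\alpha}[Q_f]_4(L)<\infty .
$$
Then, as $r=T/Y(y)\to\infty$, uniformly in $y$,
\begin{equation}\label{eq:main}
|I_\chi f(y,T)|\le(CA+o(1))\,r^\alpha\,Y(y).
\end{equation}
Moreover, for $1\le p<1/(1-\alpha)$,
\begin{equation}\label{eq:mainLp}
\limsup_{T\to\infty}T^{-\alpha}\|S_Tf\|_p\le C_pA .
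\end{equation}
The constants $C$ and $C_p$ do not depend on $f$.
\end{lemma}

\begin{proof}
Write $Y=Y(y)$ and $A^+=A+o(1)$. The constants implied by $\ll$ are independent of $f$, while the terms $o(1)$ may depend on $f$. Put
$$
R=r/4,\qquad q(L)=Q_f(L)\,\eta(L/R),\qquad w=f-f_q .
$$

\emph{The Poincar\'e series.} The vector $v=(c,d)\in\Lambda_\fa(y)$ contributes to $I_\chi f_q(y,T)$ the term
$$
T\int\chi(u)\,(\partial_d^2\Phi_\fa)\big(cT^{-1/2},(d+cu)T^{1/2}\big)\,du .
$$
The function $\Phi_\fa$ vanishes at this point unless
$$
|d+cu|\le(R/T)^{1/2}=\tfrac12Y^{-1/2}\le\tfrac12|v| .
$$
As $u$ is bounded, this forces $|c|\gg|v|$, and it confines $u$ to an interval of length $Y^{-1/2}/|c|$. Two integrations by parts bound the term by a constant times $\|\Phi_\fa\|_\infty Y^{-1/2}|v|^{-3}$. We have $\|\Phi_\fa\|_\infty\ll A^+r^\alpha$, and $\sum_{v\in\Lambda(y)}|v|^{-3}\ll Y^{3/2}$ by \eqref{eq:count}. Therefore
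$$
|I_\chi f_q(y,T)|\ll A^+r^\alpha Y .
$$

\emph{The remainder.} By Lemma~\ref{lem:poincare}, $w^\cusp=f^\cusp$, and $Q_w=Q_f-q$ is supported in $[R/2,\infty)$. The same lemma and \eqref{eq:count} give
$$
\|w\|_{W^3}\ll A^+r^\alpha,\qquad T^{1/2}\Big(\int_0^\infty[Q_w]_4^2\frac{dL}{L^2}\Big)^{1/2}\ll A^+T^{1/2}r^{\alpha-1/2}=A^+r^\alpha Y^{1/2}.
$$
We claim that $|\lambda_j(w)|\ll A^+r^{\alpha+\nu_j-1}$. If $\alpha<1-\nu_j$, then $\lambda_j(w)=(\Res_{\nu_j}\bC)\hat P_w(1-\nu_j)$, and the claim follows from the convergent Mellin integral over $[R/2,\infty)$. If $\alpha>1-\nu_j$, write $\lambda_j(w)=\lambda_j(f)-\lambda_j(f_q)$. The first term is a constant, hence $o(r^{\alpha+\nu_j-1})$. The second is given by the Mellin integral of $P_{f_q}$ over $(0,R]$. This proves the claim, and so
$$
T^{1-\nu_j}|\lambda_j(w)|\ll A^+r^\alpha Y^{1-\nu_j}\le A^+r^\alpha Y^{1/2}.
$$
Since $T=rY$ and $\theta_\cusp(f)<\alpha<1/2$, the right side of \eqref{eq:cuspbound} is $o(r^\alpha)Y^{1/2}$. Apply Lemma~\ref{lem:L2} to $w$, $Zw$ and $Z^2w$, and then Lemma~\ref{lem:smooth}. We obtain
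$$
\|I_\chi w(\cdot,T)\|_{W^2}\ll A^+r^\alpha Y^{1/2}.
$$
Now \eqref{eq:sobolev} at the point $y$ gives $|I_\chi w(y,T)|\ll A^+r^\alpha Y$, and \eqref{eq:main} is proved.

\emph{The $L^p$ bound.} For bounded $r$ the trivial estimate is $|I_\chi f|=O(rY)=O(r^\alpha Y)$. Thus there is $C_f$ such that
\begin{equation}\label{eq:uniform}
|I_\chi f(y,T)|\le C_f\,T^\alpha Y(y)^{1-\alpha}\qquad\text{for all }y\text{ and all }T>0 .
\end{equation}
For fixed $y$, \eqref{eq:main} gives $\limsup T^{-\alpha}|I_\chi f(y,T)|\le CAY(y)^{1-\alpha}$. By \eqref{eq:jensen}, $Y^{1-\alpha}\in L^p$. Dominated convergence, first on $SM$ and then in the sum \eqref{eq:whitney}, yields \eqref{eq:mainLp}.
\end{proof}

Let now $\theta(f)<\alpha<1/2$. Decreasing $\alpha$ slightly, we may assume that $1-\alpha\notin\{\nu_j\}$. By Lemma~\ref{lem:growth}, the hypothesis of Lemma~\ref{lem:main} holds with $A=0$. Then \eqref{eq:uniform} gives the bound of Theorem~\ref{thm:orbits} for $r\ge1$. For $r<1$ that bound is trivial.

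\subsection{Proof of the theorem on moments (Theorem~\ref{thm:moments}).}

Write $\theta=\theta(f)$.

\emph{Upper bounds.} If $P_f\equiv0$, then $\gamma_2\le\theta$ by Lemma~\ref{lem:L2} and \eqref{eq:cuspbound}. In general, if $\max\{\theta,1-1/p\}\ge1/2$ we use \eqref{eq:L2bound}. Otherwise we apply \eqref{eq:mainLp}, with the exponent $\max\{p,1\}$ and with $\alpha$ slightly larger than $\max\{\theta,1-1/p\}$.

\emph{The bound $\gamma_p\ge1-1/p$.} Let $p\ge1$ and $P_f\not\equiv0$, so that $f_\fa(0,d_0)\ne0$ for some $\fa$ and $d_0$. The constant term of $S_Tf$ is $\int_0^Tf_\fa(c,d+ct)\,dt$. For small $\varepsilon$, its modulus is $\gg T$ on the rectangle $|c|\le\varepsilon/T$, $|d-d_0|\le\varepsilon$. By \eqref{eq:jensen}, $\|S_Tf\|_p\gg T^{1-1/p}$.

\emph{The bound $\gamma_1\ge\theta$.} Suppose that $\|S_Tf\|_1=O(T^\alpha)$ with $\alpha>0$. We show that $f$ has no exponent with $\re s>\alpha$.

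A smooth vector $\psi$ in a cuspidal component is bounded, so $\langle J_f(\tau),\psi\rangle=O(e^{\alpha\tau})$. The coefficients of Lemma~\ref{lem:ode} with $\re s>\alpha$ are thus orthogonal to all such $\psi$, and they vanish. Hence $\theta_\cusp(f)\le\alpha$.

By \eqref{eq:smoothbysharp} and Lemma~\ref{lem:smooth}, $I_\chi f(\cdot,T)$ is $O(T^\alpha)$ in $L^1$ and $O(T)$ in every $C^m$. The Gagliardo--Nirenberg inequality then gives, for every $\varepsilon>0$,
\begin{equation}\label{eq:local}
I_\chi f(y,T)=O(T^{\alpha+\varepsilon})\quad\text{uniformly on compact sets.}
\end{equation}
By \eqref{eq:closed}, $P_f=O(L^{\alpha+\varepsilon})$, so $\hat P_f$ is holomorphic in $\re s>\alpha$.

It remains to show that $\hat P_f(1/2)=0$ if $\alpha<1/2$. Take $\chi=1$ near $0$ and $\alpha+\varepsilon<1/2$. By \eqref{eq:symbol}, the constant terms of $I_\chi f(\cdot,T)$ at the vector $(1,0)$ are
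\begin{align*}
\Big(T\int\chi(u)f_\fa(T^{-1/2},uT^{1/2})\,du\Big)_\fa&=T^{1/2}\int_\R\chi(zT^{-1/2})P_f(z^2)\frac{dz}{z^2}+O(\log2T)\\
&=T^{1/2}\hat P_f(1/2)+O(T^{\alpha+\varepsilon}).
\end{align*}
The left side is $O(T^{\alpha+\varepsilon})$ by \eqref{eq:local}. Hence $\hat P_f(1/2)=0$. As $\gamma_p$ is non-decreasing in $p$, the theorem is proved for $1\le p\le2$.

\emph{The case $p<1$.} We may assume $\theta>0$. Choose $p'\in(1,2]$ with $1-1/p'<\theta$, so that $\gamma_{p'}=\gamma_1=\theta$. By H\"older's inequality, $\gamma_1\le b\gamma_p+(1-b)\gamma_{p'}$ for some $b\in(0,1)$. Hence $\gamma_p\ge\theta$. \qed

\subsection{Proof of the theorem on coboundaries (Theorem~\ref{thm:cohomology}).}

(1) If $f$ is an $L^p$-coboundary, then $\|S_Tf\|_p$ is bounded. By Theorem~\ref{thm:moments}, $\theta(f)=0$.

(2) By interpolation we may assume that $[Q_f]_2=O(L^{-\delta})$. Let $q=Q_f\,\eta(L/R)$ and let $R\to\infty$. By Lemma~\ref{lem:poincare} and \eqref{eq:count}, $f_q$ converges in $C^1$ to a function $f_\infty$. For $1/(1+\delta)<p<1$, the subadditivity of $t\mapsto t^p$ and \eqref{eq:unfold} give
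$$
\int_{SM}\Big(\sum_{v\in\Lambda(x)}\frac{|Q_f(|v|^2)|}{|c|\,|v|}\Big)^pdx\ll\int_{\R^2}\Big(\frac{|Q_f(|v|^2)|}{|c|\,|v|}\Big)^pdv<\infty .
$$
Hence $u_q$ converges almost everywhere to a function $u_\infty\in\bigcap_{p<1}L^p$, and $f_\infty$ is the coboundary of $u_\infty$.

Apply Lemma~\ref{lem:L2} to $f-f_q$ with $T$ fixed. The first two terms tend to zero as $R\to\infty$, and we get
$$
\|S_T(f-f^\cusp-f_\infty)\|_2\ll\|f-f_\infty\|_{W^1}\qquad\text{for all }T .
$$
A function $w$ whose ergodic integrals are bounded in $L^2$ is the coboundary of any weak limit point of $-T^{-1}\int_0^TS_tw\,dt$. Adding the three transfer functions proves (2).

(3) If the transfer function $u$ is integrable, then $u_\fa$ is locally integrable, and $c\,\partial_du_\fa=f_\fa$ weakly. Test this equation against $\varepsilon^{-1}\eta_1(c/\varepsilon)\eta_2(d)$, where $\eta_1\in C_c^\infty(\R)$ has integral $1$ and $\eta_2\in C_c^\infty(0,\infty)$. As $\varepsilon\to0$ the left side tends to zero, and the right side tends to $\int\eta_2(z)f_\fa(0,z)\,dz$. Thus $P_f\equiv0$. \qed

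\section{Limit Distributions.}
\label{sec:limit}

\subsection{Proof of the limit theorems: eigenvalues (Theorem~\ref{thm:limit1}).}

If $\theta>1/2$, apply Lemma~\ref{lem:ode} to the finitely many components in the complementary series. The largest exponent with a non-zero coefficient is $\theta$. All other components together contribute $O((1+\tau)e^{\tau/2})$. This proves (1).

For (2), let $\beta_s$ be the sum of the coefficients $B_s$ of $f$ over the cuspidal components with $\Omega=s(s-1)$. The cuspidal spectrum is discrete and $1/2\notin\Exp(f)$. So Lemma~\ref{lem:ode} gives $\sum_{\re s=1/2}\|\beta_s\|_2^2<\infty$ and
$$
e^{-\tau/2}J_{f^\cusp}(\tau)-\cB(\tau)\to0\quad\text{in }L^2 .
$$
The same holds for $Z^kf$. By Lemma~\ref{lem:smooth} and the Sobolev inequality for cuspidal functions, $\|I_\chi f^\cusp(\cdot,T)\|_\infty=O(T^{1/2})$. By \eqref{eq:whitney}, the functions $e^{-\tau/2}J_{f^\cusp}(\tau)$ are uniformly bounded. Since $\cB$ is almost periodic, each $\cB(\tau)$ is an $L^2$ limit of such functions, and it has the same bound.

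The residual components contribute $o(e^{\tau/2})$. For the continuous part, we claim that $\|B_s(F_s)\|$ is square integrable on the line $s=1/2+it$. For $|t|\ge1$ this follows from Lemma~\ref{lem:ode}(1). For $|t|\le1$ it follows from \eqref{eq:Bs}, which is valid for every function in $\cS$, since $\hat Q_f$ is regular at $1/2$. Hence there are vectors $B_\pm$ in the continuous part of $L^2(SM)$ such that
$$
e^{-\tau/2}J_{f^\cont}(\tau)=\Psi(\tau)+o(1),\qquad\Psi(\tau)=e^{i\tau\mathbf t}B_++e^{-i\tau\mathbf t}B_- ,
$$
where $\mathbf t$ is multiplication by $t$ in the direct integral (E2).

By the Riemann--Lebesgue lemma, $\Psi(\tau)\to0$ weakly and $\|\Psi(\tau)\|_2^2\to\|B_+\|_2^2+\|B_-\|_2^2$. By the equality in \eqref{eq:Bs}, this limit is positive unless $\hat P_f\equiv0$. The unitary operators $e^{\pm i\tau\mathbf t}$ commute with $G$, so translations by $G$ act equicontinuously on the family $\{\Psi(\tau)\}$. By the Kolmogorov--Riesz theorem the family is precompact in $L^2_{\rm loc}$, and therefore $\Psi(\tau)\to0$ in $L^2_{\rm loc}$. Being bounded in $L^2$, it tends to zero in $L^p$ for every $p<2$. \qed

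\subsection{Separation of exponents.}
\label{sec:calculus}

Call an entire function $H$ \emph{admissible} if it is rapidly decreasing in every vertical strip. Then $H(s)=\int k_H(\tau)e^{s\tau}d\tau$, where $k_H$ decays faster than any exponential. The seminorms of $e^\tau f\circ g_{-\tau}$ in $\cS$ grow at most exponentially in $|\tau|$. We may therefore define
$$
H(Z)f=\int k_H(\tau)\,e^\tau f\circ g_{-\tau}\,d\tau\in\cS .
$$
Directly from the definitions,
\begin{equation}\label{eq:calculus}
J_{H(Z)f}(\tau)=\int k_H(\tau')J_f(\tau+\tau')\,d\tau',\qquad Q_{H(Z)f}(L)=\int k_H(\tau)Q_f(e^\tau L)\,d\tau .
\end{equation}
In particular $\hat Q_{H(Z)f}=H\hat Q_f$. The geodesic flow preserves the space of Maass distributions of a given exponent, so $\theta_\cusp(H(Z)f)\le\theta_\cusp(f)$.

\subsection{Proof of the limit theorems: resonances (Theorem~\ref{thm:limit2}).}

\emph{One exponent.} We have $(s-s_n)\hat Q_f(s)\to A_n$ as $s\to s_n$ horizontally from the right. So the $s_n$ are resonances, and $\sum|s_n|^{-3}<\infty$ by (E3). A canonical product of genus two, multiplied by $e^{-s^4}$ and normalized, gives an admissible $H_n$ with $H_n(s_m)=\delta_{nm}$. Put $f_n=H_n(Z)f$. The expansion of $Q_f$ holds trivially for $L\le1$ as well, so \eqref{eq:calculus} gives
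$$
Q_{f_n}(L)=A_nL^{s_n}+O(L^{\theta-\delta}).
$$
By interpolation, this expansion and that of $Q_f$ can be differentiated, with $\delta/2$ in place of $\delta$. Hence $\theta((Z-s_n)f_n)<\theta$. Let $1\le p<1/(1-\theta)$. By Theorem~\ref{thm:moments}, the derivative
$$
\frac d{d\tau}\big(e^{-s_n\tau}J_{f_n}(\tau)\big)=e^{-s_n\tau}J_{(Z-s_n)f_n}(\tau)
$$
decays exponentially in $L^p$. Thus $e^{-s_n\tau}J_{f_n}(\tau)$ has a limit $\beta_n$ in $L^p$.

\emph{Summation.} Apply \eqref{eq:mainLp} with $\alpha=\theta$ to $f_n$ and to $f-\sum_{n\le N}f_n$. It gives $\|\beta_n\|_p\le C_p|A_n|(1+|s_n|)^4$ and
$$
\limsup_{\tau\to\infty}\Big\|e^{-\theta\tau}J_f(\tau)-\sum_{n\le N}e^{it_n\tau}\beta_n\Big\|_p\le C_p\sum_{n>N}|A_n|(1+|s_n|)^4 .
$$
Letting $N\to\infty$ proves the convergence.

\emph{The critical moment.} Put $b(\tau)=\sum(s_n-1/2)A_ne^{it_n\tau}$. This is a non-zero almost periodic function, and $P_f(L)=L^\theta b(\log L)+o(L^\theta)$. Let $|c|<d/2$ and $T=e^\tau$. By \eqref{eq:symbol}, the constant terms of $J_f(\tau)$ at $(c,d)$ are
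$$
\Big(T\int_0^1f_\fa\big(cT^{-1/2},(d+cu)T^{1/2}\big)\,du\Big)_\fa=\int_0^1\frac{P_f(T(d+cu)^2)}{(d+cu)^2}\,du+O(1).
$$
Now fix $\tau$, and pass to the limit along a sequence $\tau_k\to\infty$ with $e^{it_n\tau_k}\to e^{it_n\tau}$ for all $n$. By \eqref{eq:jensen}, the constant terms of $\cB(\tau)$ in this sector are
$$
\int_0^1b\big(\tau+2\log(d+cu)\big)(d+cu)^{2\theta-2}\,du .
$$
By almost periodicity and uniform continuity of $b$, there are $\varepsilon>0$ and $d_k\to0$ such that this has modulus $\gg d_k^{2\theta-2}$ on the disjoint squares $|c|,|d-d_k|\le\varepsilon d_k$. Each square contributes at least a fixed positive amount to the integral of the power $1/(1-\theta)$. By \eqref{eq:jensen}, $\cB(\tau)\notin L^{1/(1-\theta)}$. \qed

\section{The Zeros of the Zeta Function.}
\label{sec:modular}

In this section $\Gamma=PSL(2,\Z)$. There is one cusp $\infty$, and $\Lambda(\Gamma g)$ is the set of primitive vectors of $\Z^2g$. There are no resonances $\nu_j$, no cuspidal eigenvalues in $(0,1/4]$, and no holomorphic cusp forms of weight two; see \cite{Iw}.

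\subsection{Poisson summation.}

\begin{lemma}\label{lem:poisson}
For $f\in\cS$ the function $\cZ_f(s)=\zeta(2s)\hat P_f(s)$ is admissible. For every admissible $H$ with $H(1)=0$, there is $f\in\cS$ with $f^\cusp=0$ and $\cZ_f(s)=\zeta(2s-1)H(s)$.
\end{lemma}

\begin{proof}
Put $\tilde f(v)=\sum_{n\ge1}n^{-2}f_\infty(v/n)$, where $f_\infty$ now denotes the constant term. By \eqref{eq:symbol}, $\tilde f$ is smooth, vanishes to infinite order at $0$, and satisfies $|\partial^k\tilde f|\ll(1+|v|)^{-|k|}$. For an even Schwartz function $\phi$ on $\R^2$, formula \eqref{eq:unfold} gives
$$
\int_{SM}f(\Gamma g)\sum_{v\in\Z^2g}\phi(v)\,dg=2c_\Gamma\int_{\R^2}\tilde f\phi\,dv .
$$
The term $v=0$ drops out because $f$ has zero average. By Poisson summation, the left side is unchanged when $\phi$ is replaced by its symplectic Fourier transform. Hence $\tilde f$ is its own symplectic Fourier transform. By the bounds on $\partial^k\tilde f$, that transform is rapidly decreasing at infinity together with its derivatives. So $\tilde f$ is a Schwartz function, and
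$$
L\tilde f(0,\sqrt L)=\sum_{n\ge1}P_f(L/n^2)
$$
is rapidly decreasing at both $0$ and $\infty$, together with its derivatives. Its Mellin transform is $\cZ_f$, which is therefore admissible.

For the second assertion, let $\psi$ be the function with $\hat\psi=H$. Put $\phi(c,d)=|c|\,\psi(c^{-2})e^{-\pi d^2}$ and $f(x)=\sum_{v\in\Lambda(x)}\phi(v)$. The function $\phi$ is a Schwartz function, vanishes to infinite order on the line $c=0$, and has integral $H(1)=0$. Hence $f\in\cS$ and $f^\cusp=0$. We have $\int\phi(c,d+ct)\,dt=\psi(c^{-2})$. For the closed horocycle of length $L$, the orbits of $n(L\Z)$ with $c=m/\sqrt L$ correspond to the invertible residues modulo $m$. Thus $P_f(L)=\sum_{m\ge1}\#(\Z/m\Z)^\times\,\psi(L/m^2)$, and $\hat P_f(s)=H(s)\zeta(2s-1)/\zeta(2s)$.
\end{proof}

By the lemma,
\begin{equation}\label{eq:Qmodular}
\hat Q_f(s)=\frac{\cZ_f(s)}{(s-1/2)\zeta(2s)} .
\end{equation}
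The poles of this function in $\re s>-1$ are the points $\rho/2$ for which some $D_{\rho,k}(f)$ is non-zero. In particular, Theorem~\ref{thm:limit1}(2) applies to every $f\in\cS$.

By \cite[Theorem 9.7]{Ti}, every interval $[n,n+1]$, $n\ge2$, contains a height $t$ at which $|\zeta(z+it)|\ge t^{-C}$ for $-1\le z\le2$. Also $|\zeta|\gg1$ on the line with real part $-1/2$. We can therefore move the line of Mellin inversion to $\re s=-1/4$. With the zeros grouped according to those heights, we obtain
\begin{equation}\label{eq:explicit}
Q_f(L)=\sum_\rho\Res_{s=\rho/2}\hat Q_f(s)L^s+O(L^{-1/4}).
\end{equation}

\subsection{Proof of the classification of coboundaries (Theorem~\ref{thm:modular}).}

We have $\zeta(\rho-1)\ne0$, and finitely many derivatives of $H$ at the points $\rho/2$ can be prescribed in Lemma~\ref{lem:poisson}. This gives the linear independence.

Clearly (2) implies (1). By Theorem~\ref{thm:cohomology}(1) and \eqref{eq:Qmodular}, (1) implies (3). If $P_f$ is bounded, then $\hat P_f$ is holomorphic in $\re s>0$, so (4) implies (3). Assume (3). By \eqref{eq:explicit}, applied to $f$ and to $Zf$, both $Q_f$ and $P_f$ are $O(L^{-1/4})$. This gives (4). Since there are no cusp forms of weight two, Lemma~\ref{lem:ode} shows that $\|S_Tf^\cusp\|_2$ is bounded. So $f^\cusp$ is an $L^2$-coboundary, and Theorem~\ref{thm:cohomology}(2) gives (2). \qed

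\subsection{Proof of the theorem on scaling exponents (Theorem~\ref{thm:hurst}).}

Let $\zeta(2s)=0$. Apply Lemma~\ref{lem:poisson} with
$$
H(z)=(z-1)(z-1/2)\,\zeta(2z)\,e^{z^2}/(z-s).
$$
Then $\hat Q_f(z)=(z-1)\zeta(2z-1)e^{z^2}/(z-s)$ has a single pole, which is simple. Hence $Q_f=AL^s+O(1)$ with $A\ne0$. By Theorem~\ref{thm:limit2}, $e^{-s\tau}J_f(\tau)$ has a non-zero limit in $L^1$.

Conversely, suppose that $e^{-s\tau}J_f(\tau)\to\beta\ne0$ in $L^1$. By Theorem~\ref{thm:moments}, $\theta(f)=\re s<1/2$, so $f$ has no Maass exponents. Let $H(z)=(z-1/2)\zeta(2z)e^{z^2}$. By \eqref{eq:Qmodular} and \S\ref{sec:calculus}, the function $H(Z)f$ has no exponents at all, so $\gamma_1(H(Z)f)=0$. On the other hand, $\|e^{-s\tau}J_f(\tau)\|_1$ is bounded on the whole real line. By \eqref{eq:calculus} and dominated convergence,
$$
e^{-s\tau}J_{H(Z)f}(\tau)\to H(s)\beta .
$$
Hence $H(s)=0$, that is, $\zeta(2s)=0$. \qed

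\subsection{Proof of Corollaries~\ref{cor:RH} and~\ref{cor:trichotomy}.}

If $f^\cusp=0$, then $\gamma_1(f)=\theta(f)\le\Theta/2$ by \eqref{eq:Qmodular}. For the function given by Lemma~\ref{lem:poisson} with $H(s)=(s-1)e^{s^2}$, every $\rho/2$ is an exponent. This proves Corollary~\ref{cor:RH}.

Under the hypothesis of Corollary~\ref{cor:trichotomy}, formula \eqref{eq:explicit} becomes
$$
Q_f(L)=\sum_\rho\frac{\cZ_f(\rho/2)}{(\rho-1)\zeta'(\rho)}\,L^{\rho/2}+O(L^{-1/4}),
$$
with rapidly decreasing coefficients. If $f$ has a Maass exponent, we are in the first case. If it has none and some coefficient above is non-zero, we are in the second. In both cases the laws of $S_Tf$ do not form a tight family, so $f$ is not a measurable coboundary. In the remaining case, condition (3) of Theorem~\ref{thm:modular} holds. \qed

\section{Proofs of Technical Lemmas.}
\label{sec:technical}

\subsection{The differential equation (Lemma~\ref{lem:ode}).}
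\label{sec:ode}

Since $J_w'=J_{Zw}$ and $Z^2-Z=\Omega-UV$, the function $J=J_w$ satisfies
$$
J''-J'-s(s-1)J=E,\qquad E=-J_{UVw},\qquad\|E(\tau)\|\le2\|Vw\| .
$$

(1) Let $m=\min\{\re s,1-\re s\}$ and $k(x)=(e^{-(1-s)x}-e^{-sx})/(2s-1)$, extended by continuity to $s=1/2$. For $x\ge0$ we have $|k(x)|\le xe^{-mx}$ and $k'=(s-1)k+e^{-sx}$. The function
$$
\cR(\tau)=\int_0^\infty k(x)E(\tau+x)\,dx
$$
solves the equation, with $\|\cR\|\ll\|Vw\|$ and $\|\cR'\|\ll(1+|s|)\|Vw\|$. So $K=J-\cR$ solves the homogeneous equation, with $\|K(0)\|\ll\|w\|_{W^1}$ and $\|K'(0)\|\ll(1+|s|)\|w\|_{W^1}$. This gives the expansions, with
$$
B_s(w)=\big(K'(0)-(1-s)K(0)\big)/(2s-1).
$$
For $s=1/2+it$, write $K$ in the basis $e^{\tau/2}\cos t\tau$, $e^{\tau/2}t^{-1}\sin t\tau$ to obtain the uniform bound.

(2) The function $J_{Uw}$ is bounded, so the coefficients vanish on $Uw$. Comparing the expansions in $J_w(\tau+1)-J_w(\tau)=\int_\tau^{\tau+1}J_{Zw}$, we find $B_s(Zw)=sB_s(w)$. Hence the matrix coefficients of $B_s$ are invariant distributions of exponent $s$. For $s\ne1/2$ these form a line, which in $\pi_{1-s}$ is spanned by $\xi\mapsto\xi(0,1)$. It remains to see that $B_s(\xi_0)\ne0$. With $T=e^\tau$,
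$$
J_{\xi_0}(\tau)(c,d)=T^s\int_0^1\big((c/T)^2+(d+cu)^2\big)^{s-1}du .
$$
On the arc $|c|<d/2$ of the unit circle, this equals $T^s\int_0^1(d+cu)^{2s-2}du+O(1)$. Pairing with a smooth function supported near $(0,1)$ shows that $B_s(\xi_0)\ne0$.

For $s=1/2$ we have $B\circ(Z-1/2)=B'$ and $B'\circ(Z-1/2)=0$. The integral above is positive, and it tends to infinity when $-d/c\in(0,1)$. Hence $B'\ne0$, and the matrix coefficients of $B$ and $B'$ span the two-dimensional space of invariant distributions.

(3) Here $s=k$ is a positive integer. The function $K=J'+(k-1)J$ satisfies $K'-kK=E$, and it is $o(e^\tau)$ by the mean ergodic theorem. Therefore $K(\tau)=-\int_0^\infty e^{-kx}E(\tau+x)\,dx$ and $\|K\|\le2\|Vw\|$. Solving $J'+(k-1)J=K$ forward from $\tau=0$ gives both bounds. \qed

\subsection{Poles and growth (Lemma~\ref{lem:growth}).}
\label{sec:growth}

We may assume that $\alpha<1$ and $\varepsilon<1$. We show that
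\begin{equation}\label{eq:poly}
|\hat P_f(s)|\le C_f|s|^{C}\qquad(\alpha+\varepsilon\le\re s\le2,\ |\im s|\ge3),
\end{equation}
with an exponent $C$ independent of $f$. This is enough. Indeed $\hat P_{Z^Nf}=s^N\hat P_f$, so \eqref{eq:poly} for all the functions $Z^Nf$ shows that $\hat Q_f$ is rapidly decreasing in the strip. We can then move the line of Mellin inversion to $\re s=\alpha+\varepsilon$.

\emph{To the right of the critical line.} Apply \eqref{eq:closed}, \eqref{eq:sobolev}, Lemma~\ref{lem:smooth} and \eqref{eq:L2bound} to the rotations of $f^\cont$. For $|v|=1$ and $L\ge1$ we get $L(f^\cont)_\fa(\sqrt Lv)=O(L^{1/2}\log2L)$. The constant terms of the $f^{(j)}$ are homogeneous. Hence, for $1/2<\re s\le3$ and $|\im s|\ge1$,
$$
|F_s(v)|\ll_f(\re s-1/2)^{-2}\qquad(|v|=1),
$$
and the same holds for all angular derivatives of $F_s$.

\emph{To the left of the critical line.} For $\varepsilon/2\le\re s\le1/2$, the $n$-th multiplier of $\cN_s$ is $O_\varepsilon(1+|n|)$. By (E1), (E3) and Cramer's rule,
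$$
|\hat P_f(s)|\ll_f|\det\bC(1-s)|^{-1}(1/2-\re s)^{-2}\qquad(\varepsilon/2\le\re s<1/2,\ |\im s|\ge1).
$$

\emph{The determinant.} By (E3) there is $a\ge2$ such that $|\det\bC(a+it)|\gg|t|^{-\kappa/2}$ for $|t|\ge1$. For a suitable constant $M$, the function $\ell=\log(M/|\det\bC|)$ is non-negative and superharmonic in $1/2<\re z<a+2$, $|\im z|>1$. Let $|t|\ge3$ and $1/2<b<1$. Consider the rectangle $b<\re z<a+1$, $|\im z-t|<3/2$. Its harmonic measure at $a+it$ has density $\gg1$ on the segment $\re z=b$, $|\im z-t|\le1$, uniformly in $b$. Therefore
$$
\int_{t-1}^{t+1}\ell(b+it')\,dt'\ll\ell(a+it)\ll\log|t| .
$$

Finally, let $s$ be as in \eqref{eq:poly}. The function $\log|\hat P_f|$ is subharmonic on the disc of radius $\varepsilon/2$ about $s$. The singularity $\log|\re z-1/2|$ is integrable, so by the three estimates above the mean of $\log|\hat P_f|$ over this disc is at most $C\log|s|+O_f(1)$. Here $C$ depends only on $\Gamma$ and $\varepsilon$. This proves \eqref{eq:poly}. \qed

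\end{document}
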